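# Covariance Estimation at the Univariate Rate: the Principal Component Sandwich

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the minimax rate for estimating the covariance function of a random curve with smooth paths, when each of $n$ curves is observed with noise at $m$ random points. For paths of smoothness $\alpha$, Cai and Yuan (2010) attained the squared error $\{\log n/(nm)\}^{2\alpha/(2\alpha+1)}+n^{-1}$. Whether the logarithm is necessary for sparsely observed curves has remained open. We show that it is not: for every $m\ge2$ the minimax rate is $(nm)^{-2\alpha/(2\alpha+1)}+n^{-1}$, the same as for the mean function. The estimator is a sum of sandwich smoothers in which one of the two univariate factors is learned from the data. It needs only fourth moments, and no rank or eigengap condition. It adapts to $\alpha$ when the design distribution is known, and a second version attains the rate when that distribution is unknown. We also prove that for bounded $m$ the logarithm is unavoidable for every estimator that is quadratic in the responses, which includes the standard smoothers. The result extends to multivariate domains with mixed smoothness and to moment functions of every order.

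## 1 Introduction

This paper finds the minimax rate for estimating a covariance function from sparse functional data with smooth sample paths. It also explains why the usual smoothers miss that rate. Let $X_1,\dots,X_n$ be independent copies of a measurable process $X$ on a set $\mathcal T$, with mean $\mu$ and covariance function $C$. We observe $T_{ij}$ and

$$Y_{ij}=X_i(T_{ij})+\epsilon_{ij},\qquad 1\le i\le n,\quad 1\le j\le m.$$

The $T_{ij}$ are i.i.d. with distribution $\pi$, the $\epsilon_{ij}$ are i.i.d. with mean zero and variance $\sigma^2$, and curves, design points and errors are independent. Put $N=nm$. The loss is the squared norm of $L^2(\pi\otimes\pi)$.

Suppose the paths lie in a reproducing kernel Hilbert space $H$ with eigenvalues of order $k^{-2\alpha}$, for example the Sobolev space of order $\alpha$ on an interval. The minimax rate for $\mu$ is then

$$N^{-2\alpha/(2\alpha+1)}+n^{-1};\tag{1}$$

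see Cai and Yuan (2011). Cai and Yuan (2010) observed that $C$ belongs to $H\otimes H$, and they estimated it at the rate

$$(\log n/N)^{2\alpha/(2\alpha+1)}+n^{-1}.\tag{2}$$

The known lower bound for $C$ is (1). We close the gap by attaining (1).

Our starting point is the sandwich smoother of Xiao, Li and Ruppert (2013). It smooths a data matrix $\mathbf Y$ by $\mathbf S_1\mathbf Y\mathbf S_2$, where $\mathbf S_1$ and $\mathbf S_2$ are univariate smoothers, so that a bivariate analysis reduces to univariate ones. Those authors applied it to covariance matrices on a fixed grid, with the same smoother on both sides. We exploit the freedom to make the two sides different. On one side we project onto a group of principal components of a pilot sandwich estimate. On the other side we use an ordinary series smoother, with a bandwidth that depends on the group.

Covariance smoothing for sparse data has a large literature. Local linear estimators were studied by Yao *et al.* (2005) and Zhang and Wang (2016). Hall *et al.* (2006) showed that a fixed eigenfunction can be estimated at a univariate rate, which is an antecedent of our construction. Wang *et al.* (2022) treated multivariate domains with a trace penalty, and their rates contain logarithmic factors. Gupta and Sriperumbudur (2026) analyzed spectral regularization under source conditions. Yan and Yao (2026) found a bivariate rate for a larger class of covariances, and Berger and Holzmann (2024) treated synchronous designs.

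The closest recent work is by Chang and Hu (2026). In a related model they obtain matching bounds when $m\gtrsim\log n$. For bounded $m$ they prove a lower bound *with* a logarithm, on a class that imposes smoothness directly on $C$. They also record that a logarithmic gap remains for the class studied here, which bounds the expected squared Sobolev norm of the paths. Our results show that the two classes behave differently.

Section 2 defines the estimator for known $\pi$. Section 3 gives its risk and the lower bounds. Section 4 allows $\pi$ to be unknown, and Section 5 treats multivariate domains and higher moments. The proofs are collected in the appendix.

## 2 The principal component sandwich

Let $\phi_1,\phi_2,\dots$ be orthonormal in $L^2(\pi)$. We identify functions with their coefficient arrays, and pad finite arrays with zeros. Thus $\|\cdot\|$ denotes both the $L^2$ norm and the Euclidean or Frobenius norm. Write $\|\cdot\|_{\rm op}$ for the operator norm and $\Pi_k$ for the projection onto the first $k$ coordinates.

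Put $\boldsymbol\phi=(\phi_1,\dots,\phi_N)^T$ and $W_{ij}=Y_{ij}\boldsymbol\phi(T_{ij})$. Given $X_i$, the $W_{ij}$ are i.i.d. with mean $\Pi_NX_i$. To eliminate $\mu$ we use the curves in pairs. For a pair $(i,i')$ define

$$D_j=\frac{W_{ij}-W_{i'j}}{\sqrt2},\qquad Z=\frac1{m(m-1)}\sum_{j\ne l}D_jD_l^T .\tag{3}$$

Then $EZ=\Pi_NC\Pi_N$. Any matrix $S_1ZS_2$ is a sandwich smoother of the raw products of responses, with series smoothers as its two factors. Form three disjoint groups of $\lfloor n/6\rfloor$ pairs, and let $Z^{(1)},Z^{(2)},Z^{(3)}$ be the group averages of $Z$.

The estimator has one tuning parameter, $K=4^J\le N$, where $J\ge0$ is an integer. Put $P=2^J=\sqrt K$. The pilot estimate is the plain sandwich

$$\tilde C=\Pi_PZ^{(1)}\Pi_P .$$

Let $u_1,\dots,u_P\in\mathbb R^P$ be its orthonormal eigenvectors, in decreasing order of the eigenvalues. Define the index blocks $\mathcal I_0=\{1\}$ and $\mathcal I_a=\{k:2^{a-1}<k\le2^a\}$ for $a\ge1$. For $0\le a\le J$ put

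$$G_a=\sum_{k\in\mathcal I_a}u_ku_k^T,\qquad w_a=\{1+\min(a,J-a)\}^2,\qquad q_a=\max\left\{P,\left\lceil\frac{K}{2^aw_a}\right\rceil\right\}.$$

For a matrix $U$ let

$$\mathcal SU=\Pi_PU\Pi_P+\sum_{a=0}^J\left\{G_aU(\Pi_{q_a}-\Pi_P)+(\Pi_{q_a}-\Pi_P)UG_a\right\}.\tag{4}$$

The *principal component sandwich* is $\hat C_K=\mathcal SZ^{(2)}$.

### 2.1 Comparison with the Cai–Yuan estimator

The Cai–Yuan estimator penalizes the norm of $H\otimes H$. In effect it keeps the coefficients $C_{jk}$ with $jk\le K$, so row $j$ receives $K/j$ of them. The total is of order $K\log K$, and this count produces the logarithm in (2).

Smooth paths give more information than $C\in H\otimes H$. They bound the *trace* of $C$ beyond frequency $k$ by a multiple of $k^{-2\alpha}$, and therefore the $k$th eigenvalue of $C$ is $O(k^{-2\alpha-1})$. When rows are indexed by principal components, this extra power of $k$ allows us to shorten the rows in block $a$ by the factor $w_a$. Since $\sum_a1/w_a$ is bounded, only $O(K)$ coefficients remain.

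The pilot cannot resolve eigenvalues below its own error. For this reason $w_a$ returns to 1 as $a$ approaches $J$.

### 2.2 Implementation and choice of $K$

The double sum in (3) equals $(\sum_jD_j)(\sum_jD_j)^T-\sum_jD_jD_j^T$. Forming the pilot, rotating $\Pi_PD_j$ into its eigenbasis, and accumulating the coefficients in (4) each take $O(K)$ operations per observation. There is one $P\times P$ eigendecomposition. The total cost is $O(NK)$, as for a series estimator of $\mu$ with $K$ terms.

To choose $K$ we use linear aggregation (Nemirovski, 2000). Let $\hat C$ be the orthogonal projection of $Z^{(3)}$ onto the linear span of $\{\hat C_K:K=4^J\le N\}$. This estimator has no tuning parameter.

## 3 Asymptotic theory

Fix $\alpha>0$ and $B\ge1$. We write $x\lesssim y$ when $x/y$ is bounded by a constant depending only on the parameters of the class, never on $n$ or $m$. We write $x\asymp y$ when this holds in both directions. Except in Section 5, $n\ge6$ and $m\ge2$. Consider the following conditions.

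- **(a)** $\sup_tEX(t)^4\le B$ and $\sigma^2\le B$.
- **(b)** $E\|X-\Pi_kX\|^2\le Bk^{-2\alpha}$ for all $k\ge1$.
- **(c)** $H$ is a separable reproducing kernel Hilbert space whose kernel is measurable and bounded by $B$. The eigenvalues of the kernel in $L^2(\pi)$ satisfy $\rho_k\le Bk^{-2\alpha}$, where $\alpha>1/2$, and $E\|X\|_H^2\le B$.

Condition (c) is the Cai–Yuan setting. It implies (b), with $B^2$ in place of $B$, when the $\phi_k$ are the eigenfunctions of the kernel. Under (c), the moment bound on $X$ in (a) follows, for a larger $B$, from a pointwise bound on the ratio $EX(t)^4/\{EX(t)^2\}^2$.

The main step is a deterministic approximation result.

**Proposition 1.** *Let $R$ be a positive semidefinite infinite matrix with $\operatorname{tr}R\lesssim1$ and $\sum_{j>k}R_{jj}\lesssim k^{-2\alpha}$ for all $k\ge1$. Construct $\mathcal S$ from an arbitrary symmetric $P\times P$ matrix $\tilde C$. Then $\mathcal S$ is an orthogonal projection of rank at most $9K$, and*

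$$\|R-\mathcal SR\|^2\lesssim K^{-2\alpha}+\|\tilde C-\Pi_PR\Pi_P\|_{\rm op}^2 .$$

**Theorem 1.** *Assume (a) and (b). Then*

$$E\|\hat C_K-C\|^2\lesssim K^{-2\alpha}+\frac KN+\frac1n,\qquad E\|\hat C-C\|^2\lesssim N^{-2\alpha/(2\alpha+1)}+\frac1n .$$

Call an estimator *quadratic* if, for each design, it is a polynomial of degree at most two in the $Y_{ij}$, with coefficients in $L^2(\pi\otimes\pi)$. The coefficients may depend on the design in any measurable way.

**Theorem 2.** *Fix $\pi$ and $H$ as in (c), and suppose also that $\rho_k\ge B^{-1}k^{-2\alpha}$. Let the errors be $N(0,\sigma^2)$ with a fixed $\sigma^2\in(0,B]$. Take suprema over the processes satisfying (a) and (c). The constants below may depend on $\sigma$.*

*(i) Every estimator $\check C$ satisfies*

$$\sup E\|\check C-C\|^2\gtrsim N^{-2\alpha/(2\alpha+1)}+n^{-1}.$$

*(ii) If the eigenfunctions satisfy $\sup_k\int\phi_k^4\,d\pi\le B$, then every quadratic estimator satisfies*

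$$\sup E\|\check C-C\|^2\gtrsim\left(\frac{\log N}{nm^2}\right)^{2\alpha/(2\alpha+1)} .$$

**Remark 1.** Theorems 1 and 2(i) show that (1) is the minimax rate for all $n$ and $m$. Part (i) is the known lower bound, and we include its short proof for completeness.

**Remark 2.** The Cai–Yuan estimator, the local linear estimator and the sandwich smoother are quadratic when their tuning parameters do not depend on the responses. This remains true after centering by a linear estimate of $\mu$. By part (ii), they are all suboptimal when $m=o(\log n)$. For bounded $m$, (2) is the best rate that a quadratic estimator can have.

**Remark 3.** Theorem 1 allows repeated eigenvalues, unbounded basis functions and any $\alpha>0$. The pilot eigenvectors need not be consistent for individual eigenfunctions of $C$. If a positive semidefinite estimate is wanted, the negative eigenvalues of $\hat C$ can be set to zero without increasing the loss.

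## 4 Unknown design distribution

Suppose now that $H$, $\alpha$ and $B$ are given but $\pi$ is unknown. Because (4) is built from univariate factors, it is enough to learn a univariate basis.

### 4.1 Construction of the basis

Let $k_t\in H$ represent evaluation at $t$. Let $\hat\pi$ be the empirical distribution of the $N_0\asymp N$ design points in the third group, and define operators on $H$ by

$$\Sigma=\int k_t\otimes k_t\,d\pi(t),\qquad \hat\Sigma=\int k_t\otimes k_t\,d\hat\pi(t).$$

The nonzero eigenvalues of $\Sigma$ are the $\rho_k$. Let $\hat\rho_1\ge\hat\rho_2\ge\cdots$ be the eigenvalues of $\hat\Sigma$, with $H$-orthonormal eigenvectors $\hat e_k$. They are obtained from the kernel matrix of those design points.

Let $K$ be the largest power of 4 not exceeding $N^{1/(2\alpha+1)}$, and put $\lambda=K^{-2\alpha}$. Set $\hat\phi_k=\hat\rho_k^{-1/2}\hat e_k$ if $k\le K$ and $\hat\rho_k\ge\lambda$, and set $\hat\phi_k=0$ otherwise. Compute the matrix $\hat R=\mathcal SZ^{(2)}$ as in Section 2, with $\hat\phi_k$ in place of $\phi_k$. Let $\hat C^*$ be the function $\sum_{j,k}\hat R_{jk}\hat\phi_j(s)\hat\phi_k(t)$, clipped to $[-B,B]$.

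### 4.2 Asymptotic theory

**Theorem 3.** *Uniformly over all design distributions and processes satisfying (a) and (c),*

$$E\|\hat C^*-C\|^2\lesssim N^{-2\alpha/(2\alpha+1)}+n^{-1}.$$

**Remark 4.** No density is assumed for $\pi$, and no bound is placed on the eigenfunctions. Unlike $\hat C$, the estimator $\hat C^*$ uses $\alpha$ and $B$.

## 5 Multivariate domains and higher moments

We return to known $\pi$ and extend the result in two directions. For $\gamma\ge0$ put

$$\rho(k)=k^{-2\alpha}\log^\gamma(ek),\qquad \|f\|_\rho^2=\sum_k\frac{\langle f,\phi_k\rangle^2}{\rho(k)},$$

with $\|f\|_\rho=\infty$ outside the closed span of the $\phi_k$. For $d\ge2$, consider the moment function

$$\Gamma(t_1,\dots,t_d)=E\{X(t_1)\cdots X(t_d)\},$$

with loss measured in $L^2(\pi^{\otimes d})$.

**Theorem 4.** *Let $n\ge2$ and $m\ge d$. Assume $\sup_tEX(t)^{2d}\le B$, $\sigma^2\le B$ and $E\|X\|_\rho^{2d-2}\le B$. There is an estimator, depending on $\alpha$ and $\gamma$, such that*

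$$E\|\hat\Gamma-\Gamma\|^2\lesssim N^{-2\alpha/(2\alpha+1)}(\log N)^{\gamma/(2\alpha+1)}+n^{-1}.$$

*If $\sup_t\sum_k\rho(k)\phi_k(t)^2\le B$ and the errors are Gaussian with a fixed positive variance, this rate is minimax.*

**Remark 5.** The rate does not depend on $d$. The series estimator of $\mu$ also attains it. Subtracting the tensor square of that estimator, clipped to $[-B,B]$, gives the same rate for $C$.

**Remark 6.** The tensor-product Sobolev space of order $\alpha$ on $[0,1]^p$ has $\gamma=2\alpha(p-1)$. The minimax rate for $C$ is therefore

$$\left\{(\log N)^{p-1}/N\right\}^{2\alpha/(2\alpha+1)}+n^{-1}.$$

Treating $C$ as a tensor-product function of $2p$ variables gives $(\log N)^{2p-1}$ in place of $(\log N)^{p-1}$; compare Wang *et al.* (2022).

## Appendix: Proofs

We use two forms of the matrix Bernstein inequality (Tropp, 2015, Theorems 6.1.1 and 7.7.1). Let $F_i$ be independent, centered, symmetric matrices with $\|F_i\|_{\rm op}\le L$ and $\sum_iEF_i^2\preceq V$, where $\|V\|_{\rm op}\le v$. In dimension $P$,

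$$E\Big\|\sum_iF_i\Big\|_{\rm op}\le\sqrt{2v\log(2P)}+\tfrac13L\log(2P).\tag{5}$$

In any dimension, for $x\ge\sqrt v+L/3$,

$$\Pr\Big(\Big\|\sum_iF_i\Big\|_{\rm op}>x\Big)\le8\Big(1+\frac{\operatorname{tr}V}v\Big)\exp\Big(-\frac{x^2}{2v+2Lx/3}\Big).\tag{6}$$

In Tropp's statement $v=\|V\|_{\rm op}$; the form (6) follows by adding a rank-one term to $V$. It extends to operators on a separable Hilbert space by compressing to increasing finite-dimensional subspaces.

**Lemma 1.** *Let $\zeta$ and $\omega$ be square-integrable random elements of separable Hilbert spaces. Let $R$ be positive semidefinite and of trace class, with eigenvalues $\lambda_1(R)\ge\lambda_2(R)\ge\cdots$.*

*(i) $\|E\,\zeta\otimes\omega\|^2\le\|E\,\zeta\otimes\zeta\|_{\rm op}\,E\|\omega\|^2$.*

*(ii) If $\zeta$ and $\omega$ lie in the same space and $E\|\zeta\|^2+E\|\omega\|^2\lesssim1$, then $\|E\,\zeta\otimes\zeta-E\,\omega\otimes\omega\|^2\lesssim E\|\zeta-\omega\|^2$.*

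*(iii) If $\operatorname{tr}R\lesssim1$ and $\sum_{j>k}R_{jj}\lesssim\rho(k)$ for all $k\ge1$, then $\lambda_k(R)\lesssim\rho(k)/k$.*

*(iv) Let $u_1,\dots,u_P$ be the ordered eigenvectors of a symmetric $P\times P$ matrix $\tilde C$, and put $e=\|\tilde C-\Pi_PR\Pi_P\|_{\rm op}$. Every unit vector $u$ in the span of $u_k,\dots,u_P$ satisfies $u^TRu\le\lambda_k(R)+2e$.*

*Proof of Lemma 1:* For each coordinate $\omega_l$ of $\omega$, the Cauchy–Schwarz inequality gives

$$\|E\,\zeta\omega_l\|^2=\sup_{\|u\|=1}\{E\langle u,\zeta\rangle\omega_l\}^2\le\|E\,\zeta\otimes\zeta\|_{\rm op}E\omega_l^2.$$

Summing over $l$ proves (i). For (ii), write the difference as $E(\zeta-\omega)\otimes\zeta+E\,\omega\otimes(\zeta-\omega)$ and use Cauchy–Schwarz.

For (iii), take $l=\lfloor k/2\rfloor$. By Ky Fan's maximum principle,

$$(k-l)\lambda_k(R)\le\sum_{j>l}\lambda_j(R)\le\sum_{j>l}R_{jj}\lesssim\rho(k).$$

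For (iv), Weyl's inequality and interlacing give

$$u^TRu\le\lambda_k(\tilde C)+e\le\lambda_k(\Pi_PR\Pi_P)+2e\le\lambda_k(R)+2e.\qquad\square$$

**Lemma 2.** *Suppose that, given some random element, $W_1,\dots,W_m$ are i.i.d. in a Euclidean space with mean $\xi$, where $m\ge d$. Assume that*

$$E\|\xi\|^{2d}\lesssim1,\qquad E\langle W_1\otimes\cdots\otimes W_d,U\rangle^2\lesssim\|U\|^2\quad\text{for all tensors }U.\tag{7}$$

*Let $Z$ be the average of $W_{j_1}\otimes\cdots\otimes W_{j_d}$ over distinct indices. Let $\bar Z$ be the average of $n'\asymp n$ independent copies of $Z$, and let $\mathcal P$ be a fixed orthogonal projection of rank $r$. Then*

$$E\|\mathcal P(\bar Z-E\xi^{\otimes d})\|^2\lesssim\frac1n+\frac rN.\tag{8}$$

*If also $E\|W_1\|^2\|\xi\|^{2d-2}\lesssim K$, then*

$$E\|\mathcal P(\bar Z-E\xi^{\otimes d})\|^2\lesssim\frac1n+\frac KN+\frac r{nm^2}.\tag{9}$$

*Proof of Lemma 2:* The conditional mean of $Z$ is $\xi^{\otimes d}$. Its variation contributes at most $E\|\xi\|^{2d}/n'$.

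Let $U$ be a unit tensor. Conditionally, $\langle Z,U\rangle$ is a $U$-statistic of order $d$, whose kernel is the symmetrization of $\langle W_1\otimes\cdots\otimes W_d,U\rangle$. Two random $d$-subsets of $\{1,\dots,m\}$ share an element with probability $O(1/m)$, and share at least two with probability $O(1/m^2)$. Hoeffding's (1948) variance formula therefore bounds the conditional variance by a multiple of

$$v_1(U)/m+v_d(U)/m^2 .$$

Here $v_c(U)$ is the conditional variance of the mean of the kernel given $c$ of its arguments. We have $Ev_1(U)\le Ev_d(U)\lesssim1$ by (7). Summing over an orthonormal basis of the range of $\mathcal P$ proves (8).

The mean of the kernel given $W_1$ is the inner product of $U$ with the symmetrization of $W_1\otimes\xi^{\otimes(d-1)}$. By Bessel's inequality, the sum of $Ev_1(U)$ over the basis is at most $E\|W_1\|^2\|\xi\|^{2d-2}$. This proves (9). $\square$

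We next check the hypotheses of Lemma 2 for $W_j=Y_j\boldsymbol\phi(T_j)$, assuming $\sup_tEX(t)^{2d}\le B$ and $\sigma^2\le B$. If $u$ is the function with coefficient tensor $U$, then

$$\langle W_1\otimes\cdots\otimes W_d,U\rangle=Y_1\cdots Y_d\,u(T_1,\dots,T_d).$$

By Hölder's inequality,

$$E(Y_1^2\cdots Y_d^2\mid T_1,\dots,T_d)\le\sup_tE\{X(t)^2+\sigma^2\}^d\lesssim1.$$

Also $\|\xi\|\le\|X\|$ and $E\|X\|^{2d}\le B$. So (7) holds. In the same way $E\{Y_1^2\phi_k(T_1)^2\|X\|^{2d-2}\}\lesssim1$ for each $k$, which gives the extra hypothesis of (9) when $K$ coordinates are used.

For the vectors $D_j$ in (3), condition on both curves and expand $D_1\otimes D_2$ into four terms. Each term is bounded as above, so (7) holds with $d=2$. Only the inequality $\|\sum_kc_k\phi_k\|\lesssim\|c\|$ was needed in these verifications, and not exact orthonormality.

*Proof of Proposition 1:* The $G_a$ are mutually orthogonal projections with sum $\Pi_P$, and $P\le q_a\le K$. Hence the terms of (4) are mutually orthogonal projections on the space of matrices. Since $\sum_a1/w_a<4$, the rank of $\mathcal S$ is

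$$P^2+2\sum_a|\mathcal I_a|(q_a-P)\le K+2\sum_a\frac K{w_a}\le9K.$$

By orthogonality and the symmetry of $R$,

$$\|R-\mathcal SR\|^2=\|(I-\Pi_P)R(I-\Pi_P)\|^2+2\sum_{a=0}^J\|G_aR(I-\Pi_{q_a})\|^2.\tag{10}$$

The Frobenius norm of a positive semidefinite matrix is at most its trace. So the first term of (10) is $O(P^{-4\alpha})=O(K^{-2\alpha})$.

Write $R=E\xi\xi^T$ for a Gaussian vector $\xi$, and put $e=\|\tilde C-\Pi_PR\Pi_P\|_{\rm op}$. Lemma 1(iii) and (iv) give

$$\|G_aRG_a\|_{\rm op}\lesssim2^{-(2\alpha+1)a}+e.$$

Apply Lemma 1(i) with $\zeta=G_a\xi$ and $\omega=(I-\Pi_{q_a})\xi$. Since $q_a\ge K/(2^aw_a)$,

$$\|G_aR(I-\Pi_{q_a})\|^2\lesssim\{2^{-(2\alpha+1)a}+e\}\,K^{-2\alpha}\,2^{2\alpha a}w_a^{2\alpha}.$$

Use $w_a\le(a+1)^2$ for the first term in braces and $w_a\le(J-a+1)^2$ for the second. As $2^{2\alpha J}=K^\alpha$, the sum in (10) is at most a multiple of

$$K^{-2\alpha}\sum_{a\ge0}2^{-a}(a+1)^{4\alpha}+eK^{-\alpha}\sum_{b\ge0}2^{-2\alpha b}(b+1)^{4\alpha}\lesssim K^{-2\alpha}+e^2.\qquad\square$$

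*Proof of Theorem 1:* The matrix $C$ is positive semidefinite. Its trace is at most $B$, and $\sum_{j>k}C_{jj}\le Bk^{-2\alpha}$ by (b). Condition on the first group, so that $\mathcal S$ is fixed. Proposition 1 and (8) bound the conditional risk of $\hat C_K$ by a multiple of

$$\frac1n+\frac KN+K^{-2\alpha}+\|\tilde C-\Pi_PC\Pi_P\|^2.$$

By (8) with $r=P^2=K$, the last term has expectation $O(1/n+K/N)$. This proves the first claim.

Now condition on the first two groups. The span of the $\hat C_K$ has dimension $O(\log N)$, and its distance from $C$ is at most $\min_K\|\hat C_K-C\|$. Applying (8) once more,

$$E\|\hat C-C\|^2\lesssim\min_KE\|\hat C_K-C\|^2+\frac1n+\frac{\log N}N.$$

Take $K\asymp N^{1/(2\alpha+1)}$. $\square$

*Proof of Theorem 2(i) and of the lower bound in Theorem 4:* For Theorem 2 take $d=2$ and $\gamma=0$. In both settings the kernel is bounded. Hence a process belongs to the class whenever $\|X\|_\rho$ is almost surely below a small constant.

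Let $\nu$ equal $-1$ with probability $2/3$ and $2$ with probability $1/3$. Then $E\nu=0$, $E\nu^2=2$, and $E\nu^d\ne0$ for $d\ge2$. Choose $K$ with $K/N\asymp\rho(K)$. For signs $\omega_k$ and a small constant $c>0$, put

$$X=\nu g_\omega,\qquad g_\omega=c\phi_1+cN^{-1/2}\sum_{k=2}^{K+1}\omega_k\phi_k.$$

Then $\|X\|_\rho\lesssim c$ and $EX=0$. The coefficient of $\Gamma$ with index $(1,\dots,1,k)$ is $E(\nu^d)c^dN^{-1/2}\omega_k$.

Even if the multipliers $\nu_i$ are revealed, changing one sign gives a Kullback–Leibler divergence of only $4c^2/\sigma^2$. Assouad's lemma (Tsybakov, 2009, Theorem 2.12) yields a risk of at least a multiple of $K/N$. This is the first term of the rate.

For the second term take $X=c\chi\nu\phi_1$. Here $\chi$ is an independent Bernoulli variable with parameter either $1/2$ or $1/2+1/(4\sqrt n)$. The divergence between the two experiments is at most $1/3$, and the squared distance between the two targets is of order $1/n$. Le Cam's two-point bound finishes the proof. $\square$

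*Proof of Theorem 2(ii):* A quadratic estimator cannot distinguish a mixture over scales from signal spread across all scales. This is the convexification principle of Donoho *et al.* (1990).

Let $K=4^J$ with $J\ge1$. Draw $a$ uniformly from $\{0,\dots,J-1\}$, draw independent uniform signs $\omega_k$, and put

$$g=\sum_kg_k\phi_k=c\sum_{b\in\{a,\,2J-a\}}2^{-(\alpha+1/2)b}\sum_{k\in\mathcal I_b}\omega_k\phi_k .$$

Then $\|g\|_H\lesssim c$. Given $g$, let $X=\pm g$ with equal probabilities. For small $c$ this process is in the class, and $C=g\otimes g$.

Fix $b<J$ and $(j,k)\in\mathcal I_b\times\mathcal I_{2J-b}$. There are at least $JK/4$ such pairs. The coefficient $\theta=C_{jk}=g_jg_k$ has prior mean zero and prior variance $v=c^4K^{-2\alpha-1}/J$. By the independence of the signs,

$$E\{\theta\,g(t)g(t')\}=v\{\phi_j(t)\phi_k(t')+\phi_k(t)\phi_j(t')\}.\tag{11}$$

Condition on the design. The $(j,k)$ coefficient of a quadratic estimator has the form $\hat\theta=\ell_0+\ell^TY+Y^TMY$ with $M$ symmetric. Because the errors are Gaussian, its variance given the curves is at least $2\sigma^4\|M\|^2$. Its mean given $g$ is

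$$\bar\theta=\ell_0+\sigma^2\operatorname{tr}M+\sum_i\sum_{l,l'}M_{il,il'}\,g(T_{il})g(T_{il'}).$$

By (11) and Cauchy–Schwarz, $E(\theta\bar\theta)\le2v\|M\|\,\Xi^{1/2}$, where

$$\Xi=\sum_i\sum_{l,l'}\phi_j(T_{il})^2\phi_k(T_{il'})^2.$$

Since $E(\bar\theta-\theta)^2\ge[E\{\theta(\theta-\bar\theta)\}]^2/v$, we obtain

$$E(\hat\theta-\theta)^2\ge v\big(1-2\|M\|\,\Xi^{1/2}\big)_+^2+2\sigma^4\|M\|^2\ge\min\Big(\frac v4,\frac{\sigma^4}{8\Xi}\Big).$$

The last step considers separately whether $\|M\|\,\Xi^{1/2}$ exceeds $1/4$.

The fourth-moment condition on the eigenfunctions gives $E\Xi\le Bnm^2$. So $\Xi\le2Bnm^2$ with probability at least $1/2$. Averaging over the design and summing over $(j,k)$, the Bayes risk is at least a multiple of

$$\min\{K^{-2\alpha},\,JK/(nm^2)\}.$$

Choose $J$ with $JK^{2\alpha+1}\asymp nm^2$. Then $J\asymp\log N$, and the claim follows. $\square$

*Proof of Theorem 3:* Since $|C|\le B$, clipping cannot increase the loss, and the loss never exceeds $4B^2$. We may therefore assume that $N$ is large.

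*Step 1: comparison of $\hat\Sigma$ with $\Sigma$.* This step is standard in kernel regression; see Caponnetto and De Vito (2007). Put $z_t=(\Sigma+\lambda)^{-1/2}k_t$. Then $\|z_t\|_H^2\le B/\lambda$. Since $\alpha>1/2$,

$$\int\|z_t\|_H^2\,d\pi(t)=\sum_k\frac{\rho_k}{\rho_k+\lambda}\lesssim K.\tag{12}$$

Apply (6) to the centered operators $N_0^{-1}z_T\otimes z_T$, where $T$ runs over the design points of the third group. We may take $x=1/2$, $L=v=B/(\lambda N_0)\asymp1/K$ and $V=L\Sigma(\Sigma+\lambda)^{-1}$. It follows that the event

$$\mathcal E=\left\{\tfrac12(\Sigma+\lambda)\preceq\hat\Sigma+\lambda\preceq\tfrac32(\Sigma+\lambda)\right\}$$

fails with probability $O(Ke^{-cK})=O(\lambda)$.

From now on, condition on these design points and suppose that $\mathcal E$ holds. By the min–max principle, $\hat\rho_k\lesssim k^{-2\alpha}$ for $k\le K+1$.

For a vector $x$ put $\Phi x=\sum_kx_k\hat\phi_k$. Every retained eigenvalue is at least $\lambda$, so

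$$\|\Phi x\|^2\le\langle\Phi x,(\Sigma+\lambda)\Phi x\rangle_H\le2\langle\Phi x,(\hat\Sigma+\lambda)\Phi x\rangle_H\le4\|x\|^2.\tag{13}$$

Thus Lemma 2 applies in the estimated basis.

Let $Q$ be the $H$-orthogonal projection onto the span of the $\hat\phi_k$. The eigenvalues of $\hat\Sigma$ on the complement are $O(\lambda)$. Hence, for $f\in H$,

$$\|f-Qf\|^2\le2\langle f-Qf,(\hat\Sigma+\lambda)(f-Qf)\rangle_H\lesssim\lambda\|f\|_H^2.\tag{14}$$

*Step 2: two coefficient vectors.* Let $X$ be an independent copy of the process, and define

$$\xi_k=\langle\Sigma(X-\mu),\hat\phi_k\rangle_H,\qquad\xi_k^\circ=\langle\hat\Sigma(X-\mu),\hat\phi_k\rangle_H.$$

Let $R$ and $R^\circ$ be their covariance matrices. Then $Z^{(1)}$ and $Z^{(2)}$ have mean $R$.

For retained indices $\xi_k^\circ=\hat\rho_k^{1/2}\langle X-\mu,\hat e_k\rangle_H$, and the other coordinates vanish. So $R^\circ$ satisfies the hypotheses of Proposition 1, and $\Phi\xi^\circ=Q(X-\mu)$. By (14) and Lemma 1(ii),

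$$\|(\Phi\otimes\Phi)R^\circ-C\|^2\lesssim\lambda.\tag{15}$$

By (13) and duality, $E_X\|\xi-\xi^\circ\|^2\le4\Delta$, where

$$\Delta=E_X\big\|(\Sigma+\lambda)^{-1/2}(\hat\Sigma-\Sigma)(X-\mu)\big\|_H^2.$$

Lemma 1(ii) then gives $\|R-R^\circ\|^2\lesssim\Delta$. For fixed $X$, the vector inside $\Delta$ is a centered average of $N_0$ independent terms $\{X(T)-\mu(T)\}z_T$. So, unconditionally, (12) gives

$$E\Delta\le N_0^{-1}\int C(t,t)\|z_t\|_H^2\,d\pi(t)\lesssim K/N.$$

*Step 3: the risk.* We have

$$\|\hat R-R^\circ\|\le\|\mathcal S(Z^{(2)}-R)\|+\|R-R^\circ\|+\|\mathcal SR^\circ-R^\circ\|.$$

Apply Proposition 1 to $R^\circ$. Its pilot error is at most $\|\Pi_P(Z^{(1)}-R)\Pi_P\|+\|R-R^\circ\|$. Two applications of (8) now bound the conditional mean of $\|\hat R-R^\circ\|^2$ by a multiple of

$$\lambda+K/N+1/n+\Delta.$$

By (13), $\Phi\otimes\Phi$ has norm at most 4. Combine this with (15), average over the design points, and add the contribution $O(\lambda)$ from the complement of $\mathcal E$. $\square$

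*Proof of the upper bound in Theorem 4:* Choose $K=2^A$, with $A\ge1$, so that $K/N\asymp\rho(K)$. Put $\xi=\Pi_KX$. Telescoping the tensor product and using Cauchy–Schwarz,

$$\|\Gamma-E\xi^{\otimes d}\|^2\le d^2\,E\|X-\xi\|^2\,E\|X\|^{2d-2}\lesssim\rho(K).$$

So we may work in $\mathbb R^K$.

From the first half of the curves we shall construct nested spaces $L_0\subset\cdots\subset L_A=\mathbb R^K$. Each $L_a$ contains the first $2^a$ coordinate vectors and has dimension at most $2^{a+1}$. In this proof, $G_a$ is the projection onto $L_a\ominus L_{a-1}$, with $L_{-1}=\{0\}$. Whatever the construction,

$$\|G_a\xi\|^2\lesssim\rho(2^a)\|X\|_\rho^2.\tag{16}$$

For $\mathbf a\in\{0,\dots,A\}^d$ write $|\mathbf a|=\sum_ja_j$, and put

$$G_{\mathbf a}=G_{a_1}\otimes\cdots\otimes G_{a_d},\qquad\Gamma_{\mathbf a}=G_{\mathbf a}E\xi^{\otimes d}.$$

The estimator is $\sum_{\mathbf a\in\mathcal A}G_{\mathbf a}\bar Z$, where $\bar Z$ is the tensor of Lemma 2 computed from the second half of the curves. By (9), it suffices to choose the spaces and the index set $\mathcal A$ so that

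$$\sum_{\mathbf a\in\mathcal A}\operatorname{rank}G_{\mathbf a}\lesssim Km,\qquad E\sum_{\mathbf a\notin\mathcal A}\|\Gamma_{\mathbf a}\|^2\lesssim\rho(K).\tag{17}$$

*Case 1: $m\ge K^{1/12}$.* Let $L_a$ be the span of the first $2^a$ coordinate vectors, and take $\mathcal A=\{\mathbf a:|\mathbf a|\le25A/24\}$. The total rank is $O(A^dK^{25/24})=O(Km)$. By (16), $\|\Gamma_{\mathbf a}\|^2\lesssim A^{\gamma d}2^{-2\alpha|\mathbf a|}$. The omitted terms therefore sum to $O(A^{(\gamma+1)d}K^{-25\alpha/12})=O(K^{-2\alpha})$. This proves (17).

*Case 2: $m<K^{1/12}$.* Put $R=E\xi\xi^T$ and $P=\lceil K^{2/3}\rceil$. We use a truncated pilot, a familiar device for heavy-tailed matrices (see Minsker, 2018). Restrict $W_{i1}$ and $W_{i2}$ to their first $P$ coordinates. Let $\tilde C$ be the average, over the first half of the curves, of

$$M_i=\tfrac12(W_{i1}W_{i2}^T+W_{i2}W_{i1}^T)\,\mathbf 1\{\|W_{i1}\|\|W_{i2}\|\le\sqrt{nP}\}.$$

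By (7) with $d=2$, every unit vector $u$ satisfies

$$E\langle u,W_{i1}\rangle^2\langle u,W_{i2}\rangle^2\lesssim1,\qquad E\|W_{i1}\|^2\langle u,W_{i2}\rangle^2\lesssim P,\qquad E\|W_{i1}\|^2\|W_{i2}\|^2\lesssim P^2.$$

By the third bound, truncation occurs with probability $O(P/n)$. By the first bound and Cauchy–Schwarz, the truncation bias is $O(\sqrt{P/n})$ in operator norm. The second bound gives $\|EM_i^2\|_{\rm op}\lesssim P$. Hence (5) shows that $e=\|\tilde C-\Pi_PR\Pi_P\|_{\rm op}$ satisfies

$$Ee\lesssim\sqrt{P/n}\,\log(2P)\lesssim A^{1+\gamma/2}K^{-\alpha-1/8}.$$

Here we used $1/n=m/N\lesssim K^{1/12}\rho(K)/K$. Also $\rho(P)\lesssim A^\gamma K^{-4\alpha/3}$. With $\delta=\min(\alpha/4,1/10)$, we conclude that

$$Ee+\rho(P)\lesssim K^{-\alpha-\delta}.$$

Let $L_a$ be spanned by the first $2^a$ coordinate vectors and the first $\min(2^a,P)$ eigenvectors of $\tilde C$. Let $s\ge1$, and let $u$ be a unit vector orthogonal to $L_{s-1}$. Then $\Pi_Pu$ is orthogonal to the eigenvectors in $L_{s-1}$. By Lemma 1(iii) and (iv),

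$$u^TRu\le2(\Pi_Pu)^TR\,\Pi_Pu+2E\|\xi-\Pi_P\xi\|^2\lesssim2^{-s}\rho(2^s)+e+\rho(P).$$

Together with (16), this gives, for $0\le s\le A$,

$$E\|G_sRG_s\|_{\rm op}\lesssim\rho(2^s)\,\eta_s,\qquad\eta_s=\min\{1,\;2^{-s}+2^{2\alpha s}K^{-\alpha-\delta}\}.\tag{18}$$

Let $s(\mathbf a)$ be the second largest entry of $\mathbf a$, counted with multiplicity. Put $\vartheta=\delta/(8\alpha)$ and take

$$\mathcal A=\{\mathbf a:|\mathbf a|\le A-\vartheta s(\mathbf a)\}.$$

For a given $s(\mathbf a)=s$, there are $O\{(s+1)^{d-2}\}$ choices of the smaller entries and of the ordering. The sum of $2^{|\mathbf a|}$ over the largest entry is geometric. So the total rank is at most a multiple of

$$K\sum_s(s+1)^{d-2}2^{-\vartheta s}\lesssim K.$$

For the bias, apply Lemma 1(i) with $\zeta=G_s\xi$ and with $\omega$ the tensor product of the other $d-1$ factors. By (16) and (18),

$$E\|\Gamma_{\mathbf a}\|^2\lesssim\eta_s\prod_j\rho(2^{a_j})\lesssim A^\gamma(s+1)^{\gamma d}\,\eta_s\,2^{-2\alpha|\mathbf a|}.$$

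An omitted index has $|\mathbf a|\ge\max(A-\vartheta s,2s)$. Summing as before,

$$E\sum_{\mathbf a\notin\mathcal A}\|\Gamma_{\mathbf a}\|^2\lesssim A^\gamma\sum_{s=0}^A(s+1)^{(\gamma+1)d}\,\eta_s\,2^{-2\alpha\max(A-\vartheta s,\,2s)}.\tag{19}$$

If $s\le\{1/2+\delta/(4\alpha)\}A$, then $\eta_s\le2^{-s}+K^{-\delta/2}\le2\cdot2^{-\delta s/2}$, and so

$$\eta_s2^{-2\alpha(A-\vartheta s)}\le2K^{-2\alpha}2^{-\delta s/4}.$$

For larger $s$,

$$\eta_s2^{-4\alpha s}\le K^{-2\alpha-\delta}\le K^{-2\alpha}2^{-\delta s}.$$

Thus (19) is $O(A^\gamma K^{-2\alpha})=O\{\rho(K)\}$, which establishes (17). $\square$
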